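# Nilpotent Kähler groups of arbitrarily large class

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we construct a smooth complex projective surface whose fundamental group is torsion-free nilpotent of class at least $n$. This disproves the conjecture that virtually nilpotent Kähler groups are virtually two-step nilpotent. In fact, every finitely generated nilpotent group is a subquotient of a torsion-free nilpotent projective group.

## 1. Introduction

A *Kähler group* is the fundamental group of a compact Kähler manifold. Its Malcev Lie algebra is quadratically presented [DGMS], and Pridham [Pr] proved the same for the whole pro-unipotent radical of its pro-algebraic completion. These restrictions exclude many nilpotent groups. The converse problem is to determine how complicated a nilpotent Kähler group can be.

Every finite group is Kähler, so the meaningful invariant is the class of a torsion-free subgroup of finite index. The previously known results are as follows.

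* Projective examples of class two come from Sommese–Van de Ven [SV], Campana [Ca] and Carlson–Toledo [CT].
* Whether class three or more occurs is Campana's nilpotency problem, dating from 1995. The conjecture that it does not is recorded in [Ro, Conjecture 1]. It holds for aspherical varieties [Ro] and for special varieties [CDHP, JL].
* Polevoy and Rogov [PR] recently found a non-compact counterexample, an affine surface whose group is virtually of class three. They also report quasi-projective examples of higher class due to Shimoji, and they state that the compact problem remains open.

We settle the compact problem.

**Theorem 1.** *For every $n\ge1$ there is a smooth complex projective surface whose fundamental group $G_n$ is torsion-free and nilpotent, with the following properties.*

(a) *Every finite-index subgroup of $G_n$ has nilpotency class at least $n$ and derived length at least $\log_2(n+1)$.*

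(b) *Every finitely generated nilpotent group is a quotient of a subgroup of $G_n$ for all sufficiently large $n$.*

We do not determine the exact class of $G_n$.

**The construction.** Let $\mathcal P$ be a finite set of linear subspaces of a Euclidean space $V$. Let $f_A(y)$ be the squared length of the orthogonal projection of $y$ to $A$, extended to a quadratic form on $V_{\mathbb C}$. We take a smooth projective model of the variety
$$z_A^4=w-f_A(y)\qquad(A\in\mathcal P),\qquad (y,w)\in V_{\mathbb C}\times\mathbb C. \tag{1}$$
Each codimension-one inclusion $A\subset B$ gives a map to an elliptic curve. The resulting one-forms satisfy cup product relations which force long nonzero commutators (§§5–6). For suitable $\mathcal P$ we prove that the fundamental group is solvable (§§2–4). A theorem of Delzant then shows that it is virtually nilpotent.

Several ingredients adapt older ideas. The commutation argument of §2 is in the tradition of Zariski, Oka–Sakamoto [OS] and Nori [No]. The configurations of §4 are a variant of Danzer's complexes $2^{\mathcal K}$ [Da], and we deform them by bending. The relation in §5 was suggested by Euler's beta function identities and the inductive structure of Fermat varieties [SK].

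**Quoted results.** We use the following three theorems.

* **(D)** [De] A solvable Kähler group is virtually nilpotent.
* **(F)** [DGMS] Let $X$ be compact Kähler. Let $\mathfrak h(X)$ be the free Lie algebra on $H_1(X,\mathbb C)$ modulo the ideal generated by the image of the dual cup product $H_2\to\Lambda^2H_1$. The complex Malcev Lie algebra of $\pi_1(X)$ is the completion of $\mathfrak h(X)$. In particular $\mathfrak h(X)\cong\operatorname{gr}\pi_1(X)\otimes\mathbb C$, for the lower central series.
* **(N)** [No, Lemma 1.5] A dominant morphism $X\to Y$ of smooth connected varieties is a topological fibre bundle over a dense Zariski-open set. If it is smooth and surjective with connected fibres, then $\pi_1(X_y)\to\pi_1(X)\to\pi_1(Y)\to1$ is exact for general $y$.

We also use resolution of singularities, the birational invariance of $\pi_1$ for smooth projective varieties, and the Lefschetz–Zariski theorems. Recall that filling in a divisor of a smooth variety divides $\pi_1$ by the normal closure of its meridians, and that subsets of codimension at least two do not affect $\pi_1$.

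## 2. Arrangements of paraboloids

Let $\mathcal Q$ be a finite set of subspaces of a real Euclidean space $V$. Write $P_A$ for the orthogonal projection to $A$. Write $A\lessdot B$ if $A\subset B$ has codimension one. In that case $f_B-f_A=\ell_{AB}^2$, where $\ell_{AB}$ is the scalar product with a unit vector of $B\cap A^\perp$.

**Lemma 2.** (a) *If $f_B-f_A$ has rank one, then $A\lessdot B$ or $B\lessdot A$.*

(b) *For distinct $A,B,C$, the forms $f_B-f_A$ and $f_C-f_A$ have no common factor.*

*Proof.* (a) A real form of rank one is semidefinite. If $f_B\ge f_A$, then $A\subset B$, and the rank of the difference is the codimension.

(b) Suppose the three forms agree on a real hyperplane. In an adapted orthonormal basis the three projections have the form $\begin{pmatrix}T&u\\u^t&d\end{pmatrix}$ with the same $T$. The equation $P^2=P$ gives
$$uu^t=T-T^2,\qquad Tu+du=u,\qquad d^2+u^tu=d.$$
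These equations have at most two solutions $(u,d)$, a contradiction.

Any other common factor gives a common quadratic factor, since a non-real linear factor comes with its conjugate. Then $P_A,P_B,P_C$ lie on a line $P_A+tD$ with $D\neq0$ real symmetric. But $(P_A+tD)^2=P_A+tD$ has at most two solutions $t$, because $D^2\ne0$. ∎

Put
$$M(\mathcal Q)=\{(y,w)\in V_{\mathbb C}\times\mathbb C: w\ne f_A(y)\text{ for all }A\in\mathcal Q\},\qquad \Pi(\mathcal Q)=\pi_1(M(\mathcal Q)).$$
Let $K_A$ be the normal subgroup generated by a meridian of $\{w=f_A\}$.

For $A\lessdot B$, take a general $y$ with $\ell_{AB}(y)=0$. By Lemma 2, no third form takes the value $f_A(y)=f_B(y)$ there. We call a small circle around this value in $\{y\}\times\mathbb C$ an *edge loop*. Its conjugacy class is independent of $y$.

**Definition.** Let $\Gamma(\mathcal Q)$ be the quotient of $\Pi(\mathcal Q)$ by the fourth powers of all meridians and all edge loops. Call $\mathcal Q$ *good* if $\Gamma(\mathcal Q)$ is solvable.

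When $A$ is deleted, an edge loop involving $A$ becomes a meridian. Hence $\Gamma(\mathcal Q)/K_A=\Gamma(\mathcal Q\setminus\{A\})$, and subsets of good sets are good. Enlarging $V$ does not change $\Gamma(\mathcal Q)$. We will repeatedly use the following fact:
$$\text{if $N_1,N_2\trianglelefteq G$ commute and $G/N_1$, $G/N_2$ are solvable, then $G$ is solvable.}\tag{2}$$
Indeed $N_1\cap N_2$ is abelian, and $G/(N_1\cap N_2)$ embeds in $G/N_1\times G/N_2$.

A *deformation* of $\mathcal Q$ consists of a smooth connected pointed variety $(S,s_0)$ and quadratic forms $f_{A,s}$ on $V_{\mathbb C}$, regular in $s$, such that
$$f_{A,s_0}=f_A,\qquad \operatorname{rank}(f_{B,s}-f_{A,s})\le1\ \text{ whenever }A\lessdot B.$$
Its *collision locus* is the set of $s$ at which two of the forms coincide. Let $\mathcal M\subset S\times V_{\mathbb C}\times\mathbb C$ be the complement of the hypersurfaces $w=f_{A,s}(y)$, and let $M_s$ be its fibre over $s$.

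**Lemma 3.** *Suppose the collision locus is empty.*

(a) *For general $s$, the map $\pi_1(M_s)\to\pi_1(\mathcal M)$ is injective.*

(b) *For $s$ near $s_0$, there is an isomorphism $\pi_1(M_s)\cong\Pi(\mathcal Q)$ preserving the conjugacy classes of meridians and edge loops.*

*Proof.* We first recall the Zariski–van Kampen argument. Let $g_1,\dots,g_m$ be distinct regular functions on a smooth connected variety $T$. Let $M_T\subset T\times\mathbb C$ be the complement of their graphs, and let $T^\circ\subset T$ be the open set where their values are distinct.

The projection $M_T\to T$ has the continuous section $w=\sqrt{-1}\,(1+\max|g_j|)$. Over $T^\circ$ it is a fibre bundle with fundamental group $F\rtimes\pi_1(T^\circ)$, where $F$ is the free group of the punctured $w$-line. The meridians of the remaining divisors of $M_T$ are the lifts, by the section, of the meridians of $T\setminus T^\circ$. Therefore
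$$\pi_1(M_T)=(F/[F,N])\rtimes\pi_1(T),\qquad N=\ker(\pi_1(T^\circ)\to\pi_1(T)).\tag{3}$$

(a) Apply (3) to $T=S\times V_{\mathbb C}$ and to $T_s=\{s\}\times V_{\mathbb C}$. The map $T^\circ\to S$ is smooth and surjective with connected fibres. By (N), $N$ is the image of $\pi_1(T_s^\circ)$ for general $s$. Thus $\pi_1(M_s)=F/[F,N]$.

(b) By (3) and Zariski's theorem, $\pi_1(M_s)=\pi_1(M_s\cap(L\times\mathbb C))$ for a general affine line $L\subset V_{\mathbb C}$. Choose $L$ general for $s_0$. The graphs over $L$ are parabolas with distinct leading coefficients. By Lemma 2, no three meet, the pairs $A\lessdot B$ are simply tangent, and all other pairs meet transversally.

These properties persist for $(s,L')$ near $(s_0,L)$, because the rank condition preserves the tangencies. Compactify in the Hirzebruch surface $\mathbb F_2$ and blow up each tangency twice. This gives a family with relative normal crossing boundary, which is topologically locally trivial. Finally, choose $L'$ general for $s$. ∎

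**Proposition 4.** *Consider a deformation of $\mathcal Q$ over $S_1\times S_2$ in which each form depends on at most one of the two factors. Suppose every divisorial component of the collision locus is pulled back from $S_1$ or from $S_2$. If $f_A$ varies nontrivially with $s_1$ and $f_B$ varies nontrivially with $s_2$, then $[K_A,K_B]=1$ in $\Pi(\mathcal Q)$.*

*Proof.* Shrink the factors so that the collision locus has codimension at least two. Removing it then does not change $\pi_1(\mathcal M)$. By Lemma 3, $\Pi(\mathcal Q)$ embeds in $\pi_1(\mathcal M)$, with meridians going to meridians.

Through a general point $(s_1,s_2,y,w)\in\mathcal M$, let $\Phi_j$ be the fibre obtained by varying only $s_j$. It is a nonempty Zariski-open subset of $S_j$. By the first part of (N), the image $N_j$ of $\pi_1(\Phi_j)$ is normal in $\pi_1(\mathcal M)$.

Since $f_A$ varies, the irreducible hypersurface $w=f_{A,s_1}(y)$ dominates $S_2\times V_{\mathbb C}\times\mathbb C$. So the general copy of $S_1$ meets it transversally at a point lying on none of the other hypersurfaces. Hence $N_1$ contains a meridian of $A$, and $K_A\subset N_1$. Likewise $K_B\subset N_2$.

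For fixed $(y,w)$, each inequation defining $\mathcal M$ involves at most one of $s_1,s_2$. Thus $\Phi_1\times\Phi_2\subset\mathcal M$, and $N_1$ commutes with $N_2$. ∎

**Corollary 5.** *Suppose $C\in\mathcal Q$ is comparable under inclusion with every member of $\mathcal Q$. If $\{A\in\mathcal Q:A\subseteq C\}$ and $\{B\in\mathcal Q:B\supseteq C\}$ are good, then $\mathcal Q$ is good.*

*Proof.* For $(s_1,s_2)\in(\mathbb C^*)^2$, deform $f_A$ to $f_C+s_1(f_A-f_C)$ for $A\subsetneq C$, and deform $f_B$ to $f_C+s_2(f_B-f_C)$ for $B\supsetneq C$. There are no collisions, because $f_A-f_C$ is pulled back from $C$ and $f_B-f_C$ from $C^\perp$. By Proposition 4, $\prod_{A\subsetneq C}K_A$ commutes with $\prod_{B\supsetneq C}K_B$. Apply (2). ∎

## 3. Squares are good

A *square* is a set $\{0,L_1,L_2,L_1+L_2\}$, where $L_1,L_2$ are distinct lines. This is the one configuration that requires a direct computation.

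Call two elements $g,h$ of a group *linked* if
$$g^4=h^4=(gh)^4=1,\qquad (gh)^2=(hg)^2.$$
This relation is symmetric. If $g_k=h^kgh^{-k}$, then $(gh)^2=g_0g_1h^2$ and $(hg)^2=g_1g_2h^2$. Therefore
$$g_kg_{k+1}\text{ is independent of $k$, commutes with $h$, and has square }1.\tag{4}$$

**Lemma 6.** *Let $G=\langle\kappa,\beta,\sigma\rangle$, where $\sigma$ is linked to both $\kappa$ and $\beta$, and $\beta$ commutes with $\sigma^{-1}\kappa\sigma$. Put*
$$H=\langle\kappa,\beta\rangle,\qquad x=\beta\kappa,\qquad y=\sigma x\sigma,\qquad J=\langle[H,H],\,x^2y^2\rangle.$$
*Then $G$ is solvable, $y$ centralizes $H$, and $J$ is normal in $G$. Modulo $J$, every $\sigma^k\kappa\sigma^{-k}$ commutes with every $\sigma^l\beta\sigma^{-l}$.*

*Proof.* Put $\alpha=\sigma^{-1}\kappa\sigma$, $\alpha_k=\sigma^k\alpha\sigma^{-k}$ and $\beta_k=\sigma^k\beta\sigma^{-k}$. Thus $\alpha_1=\kappa$ and $[\alpha_k,\beta_k]=1$. By (4), the elements $a=\alpha_k\alpha_{k+1}$ and $b=\beta_k\beta_{k+1}$ have square $1$ and commute with $\sigma$.

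The subgroups $T_\alpha=\langle\alpha_k:k\in\mathbb Z\rangle=\langle\alpha,a\rangle$ and $T_\beta=\langle\beta,b\rangle$ are normalized by $\sigma$. They are quotients of the $(2,4,4)$ triangle group $\mathbb Z^2\rtimes\mathbb Z/4$, so they are solvable. Put $G_0=\langle T_\alpha,T_\beta\rangle$ and $d=ba$. For $g\in\{a,b,d\}$ write
$$g_{ij}=\alpha^i\beta^j\,g\,(\alpha^i\beta^j)^{-1}\qquad(i,j\in\mathbb Z/4).$$

*Step 1: relations.* We have $\alpha_1^{-1}=a\alpha$, $\alpha_{-1}=a\alpha^{-1}$ and $\alpha_2=a\alpha a$, and similarly for $\beta$. The relations $[\alpha_k,\beta_k]=1$ for $k=1,-1,2$ become
$$a\,b_{10}=b\,a_{01},\qquad a\,b_{-1,0}=b\,a_{0,-1},\qquad a\,a_{10}b_{10}b_{11}=b\,b_{01}a_{01}a_{11}.$$
Rearranging and conjugating gives
$$d_{ij}=b_{ij}a_{ij}=a_{i,j+1}b_{i+1,j}=a_{i,j-1}b_{i-1,j},\tag{5}$$
$$d_{i,j+1}=d_{ij}\,d_{i+1,j}^{-1}\,d_{i+1,j+1}.\tag{6}$$
Each of the six involutions in (5) inverts $d_{ij}$ by conjugation. Let $D$ be the subgroup generated by all $d_{ij}$. By (6), it is generated by the $d_{ij}$ on any two consecutive diagonals $i+j\in\{m-1,m\}$.

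*Step 2: the subgroup $Z$ generated by all $d_{ij}^2$ is central in $D$.* Put $(p,q,r,s)=(d_{00},d_{10},d_{11},d_{01})$. By (5), $pq=a_{01}a_{10}$ and $rs=a_{10}a_{01}$. Together with (6), this gives
$$pqrs=1,\qquad s=pq^{-1}r.$$
The element $a_{10}$ inverts $q$ and $r$, and $a_{01}=pq\,a_{10}$ inverts $p$ and $s$. Conjugating $p^{-1}s=q^{-1}r$ by $a_{01}$ gives
$$ps^{-1}=(pq)(qr^{-1})(rs)=pq^2s.$$
Hence $s^{-2}=q^2$. Also $s^{-2}=(pqr)(pq^{-1}r)^{-1}=pq^2p^{-1}$, so $q^2$ commutes with $p$.

Shifting indices, the elements $d_{ij}^2$ on a diagonal $i+j=m$ agree up to inversion. They therefore commute with all $d_{kl}$ on the diagonals $m$ and $m-1$, and so are central in $D$.

*Step 3: $D$ and $Z$ are normal in $G_0$.* Both are normalized by $\alpha$ and $\beta$. Since $b=pa$, it suffices to consider $a$.

By $pq=a_{01}a_{10}$ and its shifts, the coset $Da_{ij}$ depends only on $i+j$. Now $a_{k,-k}$ inverts $d_{k,-k}$ and $d_{k,1-k}$. Hence $a$ conjugates these generators of $D$ into $D$.

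Next, $a$ inverts $d_{00}$, $d_{01}$ and $d_{0,-1}$, which handles the generators of $Z$ on three diagonals. For the fourth, note that $a=p^{-1}b$ gives $aqa=p^{-1}q^{-1}p$. Since $r=qp^{-1}s$,
$$ara=p^{-1}q^{-1}p^2s^{-1}\in Z\,pqs=Z\,s^{-1}r^{-1}s.$$
Thus $ar^2a\in Z$.

*Step 4: a solvable normal subgroup.* Put $e_{ij}=a_{ij}a_{i,j+1}$ and $h_{ij}=b_{ij}b_{i+1,j}$. By (5), $e_{ij}$ commutes with $d_{ij}$ and $d_{i,j+1}$, and
$$h_{00}=(pa)(a_{01}p)=p^2e_{00},\qquad h_{-1,0}=(a_{0,-1}p)(pa)=p^{-2}e_{0,-1}.$$
So modulo $Z$ we have $h_{ij}=e_{ij}$, and this element depends only on $i+j$. It therefore commutes modulo $Z$ with two consecutive diagonals, and hence centralizes $D/Z$. Set
$$J_0=Z\langle e_{ij}: i,j\rangle=Z\langle e_{0j}:j\rangle=Z\langle h_{i0}:i\rangle.$$
The first expression shows that $\alpha$ and $\beta$ normalize $J_0$. The group $\langle e_{0j}:j\rangle$ consists of the words of even length in the $a_{0j}$, so $a$ normalizes $J_0$. The third expression does the same for $b$. Thus $J_0\trianglelefteq G_0$.

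The group $(J_0\cap D)/Z$ is abelian. Modulo $D$, the group $J_0$ lies in $\langle a_{00},a_{10},a_{20},a_{30}\rangle$. These four involutions have product $(a\alpha)^4=1$, so they generate a quotient of $\mathbb Z^2\rtimes\mathbb Z/2$. Hence $J_0$ is solvable.

Modulo $J_0$ we have $a_{01}=a$ and $b_{10}=b$, and then $ba=ab$ by (5). So $T_\alpha$ and $T_\beta$ commute modulo $J_0$. Conversely, making them commute kills every $e_{ij}$ and every $d_{ij}^2$. Thus $J_0=[T_\alpha,T_\beta]$. It follows that $J_0$ is normal in $G$, and that $G/J_0$ and $G$ are solvable.

*Step 5: $J_0=J$.* The expression $y=(\sigma\beta\sigma)\alpha$ shows that $y$ commutes with $\beta$. The expression $y=\beta_1(\sigma\kappa\sigma)$ shows that it commutes with $\kappa$. In particular $H$ normalizes $J$. Moreover
$$xy=\beta_0\alpha_1\beta_1\sigma^2\alpha_0=\beta_0\beta_1\alpha_1\alpha_2\sigma^2=d\sigma^2,$$
so $x^2y^2=d^2$. Since $\kappa\in T_\alpha$, we obtain $J\subset J_0$.

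Conversely, $J_0$ is generated by the conjugates under powers of $\beta$ of $d^2$ and of $e_{00}=\kappa^{-1}\beta\kappa\beta^{-1}$. These all lie in $J$. ∎

**Proposition 7.** *Every square is good.*

*Proof.* By Lemma 3(b), the group $\Gamma$ of a square does not depend on the angle between its lines. So we may take the four forms to be $0,u^2,v^2,u^2+v^2$ on $\mathbb C^2$. We identify base points using the section in the proof of Lemma 3.

Suppose $u^2,v^2$ are real and nonzero, with different absolute values. The four punctures in the $w$-line are then
$$c<c+\lambda<c+\mu<c+\lambda+\mu.$$
Take their usual meridians $(\kappa,\sigma,\tau,\beta)$, from left to right, so that $z=\kappa\sigma\tau\beta$ is a large circle. Call any quadruple obtained this way *standard*. It generates $\Gamma$, and by (3) the braid monodromy acts trivially on $\Gamma$. We record four consequences.

1. At $\lambda=0$, the first two punctures are tangent, and so are the last two. The monodromy conjugates these pairs by $(\kappa\sigma)^2$ and $(\tau\beta)^2$ respectively. The products $\kappa\sigma$ and $\tau\beta$ are edge loops. So $\kappa,\sigma$ are linked, and $\tau,\beta$ are linked.

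2. At $\lambda=\mu$, the middle punctures cross transversally, so $[\sigma,\tau]=1$. Passing this crossing shows that $(\kappa,\tau,\sigma,\beta)$ is standard.

3. Take $\lambda\ll\mu$, and rotate the smaller of $u^2,v^2$ through the angle $\pm\pi$. This performs the same half twist on the first and last pairs. So the following quadruples are standard:
$$(\kappa\sigma\kappa^{-1},\ \kappa,\ \tau\beta\tau^{-1},\ \tau),\qquad(\sigma,\ \sigma^{-1}\kappa\sigma,\ \beta,\ \beta^{-1}\tau\beta).$$

4. Multiplying $(u,v)$ by a scalar running around the unit circle rotates the punctures twice. So $z^2$ is central.

By 1–3, both $(\kappa,\beta,\sigma)$ and $(\kappa,\beta,\tau)$ satisfy the hypotheses of Lemma 6. By 4, we may pass to the quotient in which $z^2=1$.

With $x=\beta\kappa$ we then have $(\sigma\tau x)^2=1$. Since $\sigma$ and $\tau$ commute, this says $\tau x\tau=y^{-1}$, where $y=\sigma x\sigma$. The two subgroups supplied by Lemma 6 are therefore
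$$\langle[H,H],x^2y^2\rangle\quad\text{and}\quad\langle[H,H],x^2y^{-2}\rangle.$$
They are equal, because $x^4\in[H,H]$. This solvable subgroup $J$ is thus normalized by all four generators. It contains $[\kappa,\beta]$.

The same argument applies to every standard quadruple. Divide by the product of the three solvable normal subgroups attached to
$$(\kappa,\sigma,\tau,\beta),\qquad(\kappa\sigma\kappa^{-1},\kappa,\tau\beta\tau^{-1},\tau),\qquad(\tau,\tau^{-1}\kappa\tau,\beta,\beta^{-1}\sigma\beta).$$
It suffices to show that the quotient is solvable. In it, $\tau$ centralizes
$$N=\langle\sigma,\ \kappa\sigma\kappa^{-1},\ \beta^{-1}\sigma\beta\rangle.$$
By (4), $\kappa$ normalizes $\langle\sigma,\kappa\sigma\kappa^{-1}\rangle$. By the last assertion of Lemma 6, it commutes with $\sigma^{-1}\beta^{-1}\sigma\beta$. Hence $\kappa$ normalizes $N$. In the same way, $\beta$ normalizes $\langle\sigma,\beta^{-1}\sigma\beta\rangle$ and commutes with $\kappa\sigma\kappa^{-1}\sigma^{-1}$. So $N$ is normal.

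Finally, $N$ lies in $\langle\kappa,\beta,\sigma\rangle$, and the quotient by $N$ is generated by $\kappa,\beta,\tau$. Both are solvable by Lemma 6. ∎

## 4. Good configurations in every dimension

Call a finite set $\mathcal P$ of subspaces of $V$ *balanced* if it contains a complete flag from $0$ to $V$, and there are signs $\varepsilon(A,B)=\pm1$, for $A\lessdot B$ in $\mathcal P$, such that
$$\sum_{C\in\mathcal P,\ A\lessdot C\lessdot B}\varepsilon(A,C)\,\varepsilon(C,B)=0\qquad\text{for all }A,B\in\mathcal P.\tag{7}$$

**Theorem 8.** *For every $n\ge1$ there is a balanced set $\mathcal P_n$ in $\mathbb R^n$ which is good for every Euclidean structure.*

Take $\mathcal P_1=\{0,\mathbb R\}$. It is good because it is part of a square. Given $\mathcal P=\mathcal P_n$ in $V$, we now construct $\mathcal P'=\mathcal P_{n+1}$ in $V'=V\oplus\mathbb R$.

### 4.1. A coloured graph

Let $\mathbb Re_i$, for $i\in I$, be the lines belonging to $\mathcal P$. For $F\in\mathcal P$ put $I(F)=\{i:e_i\in F\}$.

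Consider the edge graph of the cube $\{0,1\}^I$, with edges coloured by their direction $i\in I$. Let $\Omega$ be its mod $2$ homology cover. Explicitly, fix a vertex $o$ of the cube. A vertex of $\Omega$ is a mod $2$ edge chain $x$ with $\partial x=o+v(x)$ for some vertex $v(x)$. Its $i$-neighbour is obtained by adding the $i$-edge at $v(x)$. The graph $\Omega$ is finite and bipartite.

For $J\subset I$, a *$J$-component* is a connected component of the graph obtained by keeping only the edges with colours in $J$. Let $R_i(x)$ be the $(I\setminus\{i\})$-component of $x$, and call it an *$i$-region*. The two ends of an $i$-edge lie in different $i$-regions.

**Lemma 9.** (a) *Vertices $x,x'$ lie in the same $J$-component if and only if $R_i(x)=R_i(x')$ for all $i\notin J$.*

(b) *Two distinct $i$-regions are joined by at most one edge.*

*Proof.* In a connected graph, every mod $2$ chain with boundary $v+v'$ is represented by a walk from $v$ to $v'$. So $x,x'$ lie in the same $J$-component exactly when $v(x)$, $v(x')$ and the support of $x+x'$ lie in one face of the cube with direction set $J$. Intersecting facets gives (a).

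For (b), suppose the $i$-edges $\{x,x+e\}$ and $\{x',x'+e'\}$ join the same two regions, with $x,x'$ in the same region. Then $x+x'$ and $x+x'+e+e'$ are supported in opposite facets, neither of which contains an $i$-edge. This forces $e=e'$, and then $x=x'$. ∎

### 4.2. The subspaces

Choose a real number $t_{i,R}$ for each colour $i$ and each $i$-region $R$. Put
$$p(x)=\sum_{i\in I}t_{i,R_i(x)}\,e_i\in V,\qquad W(F,x)=F+\mathbb R\,(p(x),1)\subset V',$$
$$\mathcal P'=\{0\}\cup\{W(F,x):F\in\mathcal P,\ x\in\Omega\}.$$
Suppose $R_i(x)\neq R_i(x')$ for some $i\notin I(F)$. Then $p(x)-p(x')\in F$ is a nontrivial linear condition on the numbers $t_{i,R}$. Choose these numbers to avoid all of the finitely many such conditions. By Lemma 9(a),
$$W(F,x)\subseteq W(F',x')\iff F\subseteq F'\text{ and }x,x'\text{ lie in the same }I(F')\text{-component}.\tag{8}$$
In that case $W(F',x')=W(F',x)$. In particular, the lines $L_x=W(0,x)$ correspond bijectively to the vertices of $\Omega$, and the planes of $\mathcal P'$ correspond to its edges.

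For example, $\mathcal P_2$ is a square. The set $\mathcal P_3$ consists of $0$, $\mathbb R^3$, and the spans of the vertices and edges of a possibly self-intersecting octagon in an affine plane.

The set $\mathcal P'$ contains a complete flag. Let $\varepsilon(0,L_x)=\pm1$ according to the bipartition of $\Omega$, and put
$$\varepsilon(W(F,x),W(F',x))=\varepsilon(F,F').$$
For $A=0$, equation (7) holds because the two ends of an edge have opposite signs. For $A\ne0$, it follows from (8) and the same equation for $\mathcal P$. So $\mathcal P'$ is balanced.

### 4.3. Bending

Fix any Euclidean structure on $V'$. For an $i$-region $R$ put
$$\mathcal A_{i,R}=\{W(F,x): e_i\notin F,\ x\in R\}.$$
By (8), these sets are disjoint for distinct $i$-regions. Call $L_x,L_{x'}$ *adjacent* if $x,x'$ are joined by an edge.

**Lemma 10.** *Let $R\ne R'$ be $i$-regions, and let $A\in\mathcal A_{i,R}$ and $B\in\mathcal A_{i,R'}$. Unless $A$ and $B$ are adjacent lines, $[K_A,K_B]=1$ in $\Pi(\mathcal P')$.*

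*Proof.* For a linear functional $\varphi$ on $V'_{\mathbb C}$, put $g_\varphi(v)=v+\varphi(v)e_i$. Move the complexified members of $\mathcal A_{i,R}$ by $g_\varphi$, move those of $\mathcal A_{i,R'}$ by $g_\psi$, and fix all others. Restrict $\varphi$ and $\psi$ to Zariski neighbourhoods of $0$ on which these maps are invertible and the moved subspaces are nondegenerate for the complexified scalar product. Orthogonal projection then defines regular families of quadratic forms, and each form determines its subspace.

All inclusions persist. Indeed, by (8), a nonzero member of $\mathcal P'$ contained in a member of $\mathcal A_{i,R}$ also belongs to $\mathcal A_{i,R}$. A member containing a member of $\mathcal A_{i,R}$ either belongs to $\mathcal A_{i,R}$, or contains $e_i$ and is invariant under every $g_\varphi$. The same holds for $R'$. So we have a deformation of $\mathcal P'$.

The only collision conditions involving both parameters are
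$$g_\varphi A_1=g_\psi B_1,\qquad A_1\in\mathcal A_{i,R},\quad B_1\in\mathcal A_{i,R'}.$$
Since $e_i\notin A_1$, the subspace $g_\varphi A_1$ determines $\varphi|_{A_1}$. So this condition has codimension at least $\dim A_1$, even for fixed $\psi$. If $A_1=L_x$ and $B_1=L_{x'}$, it forces $p(x)-p(x')\in\mathbb Re_i$. By (8), $x$ and $x'$ are then joined by an $i$-edge.

If no edge joins $R$ to $R'$, Proposition 4 applies directly. Otherwise there is exactly one such edge $\{x,x'\}$, by Lemma 9(b), with $x\in R$ and $x'\in R'$. By hypothesis and symmetry we may assume $B\ne L_{x'}$.

Restrict $\psi$ to the functionals vanishing on $L_{x'}$. The one remaining divisorial collision condition now involves only $\varphi$. The subspace $A$ still moves, and so does $B$, since $B\not\subset L_{x'}$. Apply Proposition 4. ∎

### 4.4. Proof of Theorem 8

Let $L\subset V'$ be a line not contained in $V$. Then
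$$\mathcal P_L=\{L+F:F\in\mathcal P\}$$
is good. Indeed $f_{L+F}=f_L+f_{(L+F)\cap L^\perp}$. After the substitution $w\mapsto w-f_L$, we obtain the arrangement of $\mathcal P$ for the Euclidean structure induced by the projection $V\cong L^\perp$.

Suppose $\mathcal P'$ is not good, and let $\mathcal Q\subset\mathcal P'$ be a minimal subset that is not good. By (2), no two distinct members $A,B\in\mathcal Q$ satisfy $[K_A,K_B]=1$. Lemma 10 therefore gives:

$(*)$ If $W(F,x),W(F',x')\in\mathcal Q$ are not adjacent lines, then $R_i(x)=R_i(x')$ for every $i\notin I(F)\cup I(F')$.

*Case 1: $\mathcal Q$ contains no adjacent lines.* For each $i$, all members $W(F,x)\in\mathcal Q$ with $i\notin I(F)$ have the same value $t_{i,R_i(x)}$. Call it $t_i$, and put $t_i=0$ if there is no such member.

Every nonzero member of $\mathcal Q$ then contains the line $L=\mathbb R(\sum t_ie_i,1)$. So $\mathcal Q\subset\{0\}\cup\mathcal P_L$. This set is good by Corollary 5 with $C=L$, a contradiction.

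*Case 2: $\mathcal Q$ contains $L_x$ and $L_{x'}$, where $\{x,x'\}$ is an $i$-edge.* No further line $L_y\in\mathcal Q$ is adjacent to $L_x$. Otherwise $y$ and $x'$ would be non-adjacent by bipartiteness, while $R_i(y)=R_i(x)\ne R_i(x')$, contrary to $(*)$. The same holds with $x$ and $x'$ exchanged.

So any other nonzero member $W(F,y)\in\mathcal Q$ satisfies $(*)$ with both $L_x$ and $L_{x'}$. Since $R_i(x)\neq R_i(x')$, we must have $e_i\in F$. Also $R_j(y)=R_j(x)$ for all $j\notin I(F)$, so $W(F,y)=W(F,x)$. Thus
$$\mathcal Q\subset\{0,L_x,L_{x'}\}\cup\{W(F,x):e_i\in F\}.$$
Every member of the right-hand side is comparable with $C=W(\mathbb Re_i,x)=L_x+L_{x'}$. The members contained in $C$ form a square, and those containing $C$ lie in $\mathcal P_{L_x}$. By Proposition 7 and Corollary 5 this set is good, again a contradiction. ∎

## 5. The projective varieties and their one-forms

From now on $i=\sqrt{-1}$. Let $\mathcal P=\mathcal P_n$, and let $U\to M(\mathcal P)$ be the étale $(\mathbb Z/4)^{\mathcal P}$-cover defined by (1). It is connected, because the meridians map to the standard generators of the deck group. Let $X$ be a smooth projective variety birational to $U$. It has dimension $n+1$.

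**Lemma 11.** *The group $\pi_1(X)$ is virtually nilpotent.*

*Proof.* We may assume that $X$ contains $U$, so that $\pi_1(U)\to\pi_1(X)$ is onto.

A meridian or edge loop is a small circle in a line $\{y\}\times\mathbb C$. Its fourth power lifts to $U$. Every such lift winds around a puncture of an algebraic curve in $U$. Since $X$ is projective, the map from this curve to $X$ extends over the puncture, so the lift is null-homotopic in $X$.

Hence $\pi_1(X)$ is a quotient of a subgroup of $\Gamma(\mathcal P)$. It is solvable by Theorem 8, and (D) applies. ∎

Orient every member of $\mathcal P$. For $A\lessdot B$, fix the sign of $\ell_{AB}$ by requiring that the orientation of $A$, followed by the corresponding unit vector, gives the orientation of $B$.

Let $E$ be the smooth projective model of the elliptic curve $\eta^2=1-\xi^4$, with holomorphic form $\omega=d\xi/\eta$. Since $z_A^4-z_B^4=\ell_{AB}^2$, the formula $(\xi,\eta)=(z_B/z_A,\ \ell_{AB}/z_A^2)$ defines a nonconstant map to $E$. The pullback of $\omega$ is the holomorphic one-form
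$$\omega_{AB}=\frac{z_A\,dz_B-z_B\,dz_A}{\ell_{AB}}$$
on $X$. These forms belong to distinct characters of the deck group of $U$, so they are linearly independent. By the Hodge decomposition, the classes of all the $\omega_{AB}$ and $\overline\omega_{AB}$ are linearly independent in $H^1(X,\mathbb C)$.

**Proposition 12.** *For a suitable model $X$, the class*
$$[\omega_{AC}\wedge\overline\omega_{CB}]\in H^2(X,\mathbb C)\qquad(A\lessdot C\lessdot B)$$
*depends only on $A$ and $B$.*

*Proof.* Let $C,C'$ be two intermediate subspaces. Write $a,b,c,c'$ for $z_A,z_B,z_C,z_{C'}$, and put
$$\ell=\ell_{AC},\qquad m=\ell_{CB},\qquad\ell'=\ell_{AC'},\qquad m'=\ell_{C'B}.$$
The pairs $(\ell,m)$ and $(\ell',m')$ are orthonormal coordinates on $B\cap A^\perp$ with the same orientation. Therefore
$$m'-i\ell'\text{ is a nonzero constant multiple of }m-i\ell.\tag{9}$$

The functions $[a:b:c:c':\ell:m]$ map $U$ dominantly to the surface $\Sigma\subset\mathbb P(1,1,1,1,2,2)$ defined by
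$$a^4-c^4=\ell^2,\qquad c^4-b^4=m^2,\qquad a^4-c'^4=\ell'^2.$$
On $\Sigma$, the coordinates $a,b,c$ have no common zero. Any two of them have only finitely many common zeros, and so do $c$ and $a^4-b^4$.

Consider the rational maps from $\Sigma$ to $E$ given by
$$p=(a/c,\ i\ell/c^2),\qquad q=(b/c,\ m/c^2).$$
They satisfy $p^*\omega=i\omega_{AC}$ and $q^*\omega=\omega_{CB}$, and $(p,q)$ is dominant. Define $p',q'$ in the same way using $C'$. Let $\widetilde\Sigma\to\Sigma$ be a resolution on which all four maps are morphisms. We choose $X$ to map regularly to each of the finitely many surfaces $\widetilde\Sigma$ so obtained. It suffices to prove
$$[p^*\omega\wedge q^*\overline\omega]=[p'^*\omega\wedge q'^*\overline\omega]\quad\text{on }\widetilde\Sigma.\tag{10}$$

*The classes as divisors.* Let $\rho(\xi,\eta)=(i\xi,\eta)$, so that $\rho^*\omega=i\omega$. Let $T_k\subset E\times E$ be the graph of $\rho^k$. The class of the diagonal $T_0$ is the sum of the two fibre classes and of nonzero multiples of $\omega_1\wedge\overline\omega_2$ and $\overline\omega_1\wedge\omega_2$. Since $T_k=(\rho^k\times1)^*T_0$,
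$$\sum_{k\in\mathbb Z/4}i^{-k}[T_k]=\lambda\,[\omega_1\wedge\overline\omega_2]\qquad\text{with }\lambda\ne0.$$
So, up to the factor $\lambda$, the two sides of (10) are the classes of the divisors with complex coefficients
$$\Delta=\sum_k i^{-k}(p,q)^*T_k,\qquad\Delta'=\sum_k i^{-k}(p',q')^*T_k.$$

*Non-exceptional curves.* Let $Z\subset\widetilde\Sigma$ be an irreducible curve that is not contracted in $\Sigma$, with valuation $\nu$. We claim that its coefficient in $\Delta$ is
$$\begin{cases}i^{-k}\min\{\nu(b/a-i^k),\ \nu((m-i\ell)/a^2)\}&\text{if }b/a\equiv i^k\text{ on }Z,\\[2pt]0&\text{if there is no such }k.\end{cases}\tag{11}$$

Suppose first that $c$ does not vanish identically on $Z$. In the affine chart, $T_k$ has ideal $(\xi_2-i^k\xi_1,\ \eta_2-\eta_1)$. This pulls back to
$$\big((b-i^ka)/c,\ (m-i\ell)/c^2\big).$$
It can vanish on $Z$ only if $b=i^ka$ there. In that case $a/c$ is a unit along $Z$, because $a$ and $b$ cannot both vanish on $Z$. This gives (11).

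Suppose instead that $c$ vanishes on $Z$. Then $a$, $b$ and $a^4-b^4$ do not. Each of $p,q$ maps $Z$ to one of the two points of $E$ at infinity. These two points are exchanged by $\rho$, and $1/\xi$ is a local parameter at each. So the image of $Z$ lies on exactly two of the graphs, whose indices differ by $2$. For either index $k$, the local equation of $T_k$ pulls back to $c/b-i^{-k}c/a$, which has valuation $\nu(c/a)$. The two contributions cancel. This proves (11).

By (9), the expression (11) is the same for $C$ and $C'$. Hence $\Delta-\Delta'$ is supported on curves contracted in $\Sigma$.

*Exceptional curves.* On $\Sigma$, the map $p$ is regular away from $a=c=0$, and $q$ is regular away from $b=c=0$. These sets are disjoint. So on every contracted curve one of $p,q$ is constant, and $p^*\omega\wedge q^*\overline\omega$ restricts to zero. The same holds for $p',q'$.

Thus $\Delta-\Delta'$ has intersection number zero with every contracted curve. The intersection matrix of these curves is negative definite. Therefore $\Delta=\Delta'$, which proves (10). ∎

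## 6. Proof of Theorem 1

By Lemma 11, $\pi_1(X)$ has a torsion-free nilpotent subgroup $G_n$ of finite index. Let $Y\to X$ be the corresponding finite étale cover. By the Lefschetz theorem, $G_n$ is also the fundamental group of a smooth projective surface in $Y$.

For $A\lessdot B$, let $\theta_{AB}\in H^1(Y,\mathbb C)$ be the pullback of $[\omega_{AB}]$ if $\dim A$ is even, and of $[\overline\omega_{AB}]$ if $\dim A$ is odd. These classes are linearly independent. By Proposition 12 and its complex conjugate, $\theta_{AC}\cup\theta_{CB}$ is independent of $C$.

Let $E_{AB}$ denote the matrix units indexed by $\mathcal P$. Let $\mathfrak n$ be the nilpotent Lie algebra spanned by those with $A\subsetneq B$. Put
$$\theta=\sum_{A\lessdot B}\varepsilon(A,B)\,\theta_{AB}\otimes E_{AB}\in H^1(Y,\mathbb C)\otimes\mathfrak n.$$
By (7),
$$\tfrac12[\theta,\theta]=\sum_{A\lessdot C\lessdot B}\varepsilon(A,C)\varepsilon(C,B)\,(\theta_{AC}\cup\theta_{CB})\otimes E_{AB}=0.$$
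This says exactly that the linear map $\theta:H_1(Y,\mathbb C)\to\mathfrak n$ extends to a Lie algebra homomorphism $\mathfrak h(Y)\to\mathfrak n$. By linear independence, the image of $H_1(Y,\mathbb C)$ contains every $E_{AB}$ with $A\lessdot B$.

Choose a complete flag $F_0\lessdot\dots\lessdot F_n$ in $\mathcal P$, and put $E_k=E_{F_{k-1}F_k}$. The matrices $E_1,\dots,E_n$ generate the Lie algebra of all strictly upper triangular matrices of size $n+1$.

**(a)** By (F), we obtain a unipotent representation of $G_n$ whose Zariski closure contains the unitriangular group of size $n+1$. That group has class $n$ and derived length $\lceil\log_2(n+1)\rceil$. Complex unipotent groups are connected, so every finite-index subgroup of $G_n$ has the same Zariski closure. Class and derived length do not increase under taking images or Zariski closures. This proves (a).

**(b)** Fix $r$ and $c$. For all large $n$, there is a word of length $n$ in the letters $1,\dots,r$ containing every word of length $c$ as a consecutive subword. Let $N_j$ be the sum of those $E_k$ for which the $k$-th letter is $j$. The monomials of length at most $c$ in $N_1,\dots,N_r$ are nonzero matrices with pairwise disjoint supports, so they are linearly independent.

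Lift the $N_j$ to $H_1(Y,\mathbb C)$. The resulting map from the free Lie algebra on $r$ generators to $\mathfrak h(Y)=\operatorname{gr}G_n\otimes\mathbb C$ is injective in degrees at most $c$. This is a Zariski-open condition on $H_1(Y,\mathbb C)^r$. It therefore also holds for the classes of some elements $g_1,\dots,g_r\in G_n$.

The graded Lie ring of a free group is the free Lie ring. Hence every relation among $g_1,\dots,g_r$ lies in the $(c+1)$-st term of the lower central series of the free group. So $\langle g_1,\dots,g_r\rangle$ surjects onto every $r$-generated nilpotent group of class at most $c$. ∎
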